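\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Vac}{\mathrm{Vac}}
\newcommand{\Hoch}{\mathrm{Hoch}}
\newcommand{\Fact}{\mathrm{Fact}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Sym}{\mathrm{Sym}}
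\newcommand{\Res}{\mathrm{Res}}
\DeclareMathOperator*{\colim}{colim}

\title{Kontsevich's Swiss cheese conjecture for chiral algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To a unital factorization algebra $A$ on a smooth variety we attach a Hochschild object $\Hoch(A)$, whose underlying $D$-module consists of the derived endomorphisms of the vacuum module. Among oplax factorization algebras, it is the universal associative algebra acting on $A$. We prove that $A$ has a centre among genuine factorization algebras if and only if a locality condition holds, and that this centre is then $\Hoch(A)$. The condition can fail, but it holds for every conformal vertex algebra. Thus the chiral forms of the conjectures of Deligne and Kontsevich are true for all vertex operator algebras, with no finiteness assumption. We deduce an $E_3$-action on the Hochschild cochains of any conformal vertex algebra over $\mathbb{C}$.
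\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Kontsevich's \emph{Swiss cheese conjecture} \cite{kontsevich} says that the Hochschild cochains of an $E_n$-algebra $A$ form the universal $E_{n+1}$-algebra acting on $A$. In Lurie's formulation, they form the terminal associative algebra in $E_n$-algebras over which $A$ is a left module. Proofs can be found in \cite{dtt,hkv,lurie,thomas}. De Leger \cite{deleger} recently built a Hochschild object and a Swiss cheese action for algebras over an arbitrary coloured operad, and conjectured the universal property in that generality.

The same question is of particular interest for vertex algebras and for their geometric counterparts, the chiral or factorization algebras of Beilinson and Drinfeld \cite{bd}. Tamarkin \cite{tamarkin} found a chiral analogue of the Gerstenhaber structure on the deformation cohomology of a chiral algebra, regarded as a pro-object, and conjectured that it exists up to homotopy on cochains. Costello, Dimofte and Gaiotto \cite{cdg} expect that the bulk operators of a holomorphic-topological field theory can be recovered as the derived centre of a boundary vertex algebra. Zeng \cite[Section 6.4.2]{zeng} formulates the corresponding Deligne conjecture, and predicts an $E_3$-structure when the vertex algebra is conformal. Butson \cite[Section 1.4.2]{butson} invokes the universal property of the derived centre in his study of Coulomb branches.

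The operadic proofs do not apply here, because vertex algebras are not the algebras over an operad. The obstacle is the locality axiom, which asks that the pole of an operator product have finite order but does not bound this order. In particular there are no free vertex algebras, and one cannot obtain a centre from the adjoint functor theorem.

Our main results are Theorems \ref{theoremmain} and \ref{theoremconformal}. The first one determines when a factorization algebra $A$, on a variety of any dimension, has a centre. This happens exactly when certain $D$-modules of homomorphisms between vacuum modules are supported on the diagonal, in which case we call $A$ \emph{local}. The centre is then an associative algebra in factorization algebras, it is terminal among those acting on $A$, and its underlying $D$-module consists of the derived endomorphisms of the vacuum module. The second theorem states that every conformal vertex algebra is local, and that its centre lies in conformal weight zero. The predicted $E_3$-structure follows (Corollary \ref{corollarye3}). We also prove locality for chiral algebras with finitely many free generators, such as Kac-Moody algebras at the critical level, and we exhibit a vertex algebra which has no centre.

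Our method is to enlarge the category until Lurie's strategy for centralizers \cite[Section 5.3.1]{lurie} can be carried out, and then to decide when the result lies in the original category. The enlargement is combinatorial. It uses Borcherds' partitioned finite sets and singular tensor product \cite{borcherds}, whose relation to factorization algebras was studied by Cliff \cite{cliff}. The idea that the centre should arise from the endomorphisms of the unit in a factorization category is folklore, and we understand it to go back to unpublished work of Rozenblyum. We know of no written proof of the universal property, nor of an earlier form of the locality criterion. We work throughout with factorization modules, and we do not compare our object with Tamarkin's explicit complex.

The plan is the following.

Section \ref{sectionpreliminaries} fixes our conventions on $D$-modules, factorization algebras, their modules and their centres.

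In Section \ref{sectionconstruction}, we construct $\Hoch(A)$ and prove its universal property among oplax factorization algebras. No hypothesis on $A$ is needed at this stage.

Section \ref{sectionconjecture} contains the proof of the locality criterion.

In Section \ref{sectionvertex}, we check the criterion in examples, and we construct the $E_3$-action.

\section{Preliminaries}\label{sectionpreliminaries}

\subsection{$D$-modules}

We work over a field $k$ of characteristic zero. Categories, limits and algebras are understood in the $\infty$-categorical sense. We write $\Hom$ for mapping complexes and $\Map$ for mapping spaces.

We fix a smooth separated variety $X$ of positive dimension, with an action of an affine algebraic group $G$. The reader may take $G$ trivial until Section \ref{sectionvertex}. For a smooth $G$-variety $U$, let $\cD(U)=\mathrm{QCoh}(U_{\mathrm{dR}}/G)$ be the derived category of weakly equivariant left $D$-modules \cite{gr}. It is symmetric monoidal, with unit $\cO$. The pullback $f^*$ is symmetric monoidal, and $f_*$ denotes its right adjoint. We use the following standard facts.

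\begin{enumerate}
\item[(D1)] $\cD$ satisfies descent for covers by invariant open sets. For an open embedding $j$, the functor $j_*$ is fully faithful and commutes with pullbacks.
\item[(D2)] Let $i$ be the embedding of a smooth closed subvariety $Y$, with complement $j$. An object $M$ is \emph{supported on $Y$} if $j^*M=0$. By Kashiwara's lemma, $i^*$ has a fully faithful left adjoint $i_!$ whose image consists of these objects, and there is a fibre sequence $i_!i^*M\to M\to j_*j^*M$.
\item[(D3)] External products generate $\cD(U\times U')$ under colimits.
\end{enumerate}

For a non-empty finite set $I$, we write $\Delta:X\to X^I$ for the main diagonal. We often omit pullbacks from the notation.

\subsection{Partitioned sets}

\begin{definition}\cite{borcherds}
Let $\bF$ be the category whose
\begin{itemize}
\item objects are finite sets, possibly empty, partitioned into \emph{blocks},
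\item morphisms are the functions such that the preimage of each block is empty or contained in a block.
\end{itemize}
It is symmetric monoidal under the disjoint union $\sqcup$, which keeps all blocks separate.
\end{definition}

A non-empty finite set is regarded as having a single block. For two such sets, $I+K$ denotes their disjoint union, again with a single block. A \emph{refinement} is an identity function to a finer partition. A \emph{diagonal map} is a surjective morphism which sends each block onto a block. Every surjective morphism is a refinement followed by a diagonal map.

For $J\in\bF$, let $U_J\subset X^J$ be the open set where coordinates from different blocks are distinct, and put $\cD(J):=\cD(U_J)$. A morphism $f:I\to J$ induces a map $U_J\to U_I$, hence a functor $f^*:\cD(I)\to\cD(J)$. Refinements induce open embeddings, and diagonal maps induce closed embeddings.

\subsection{Factorization algebras}

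Let $\cC$ be the category of sections of the cocartesian fibration classified by $J\mapsto\cD(J)$. An object $M$ consists of objects $M(J)\in\cD(J)$ and coherent maps
\begin{equation}\label{equationstructure}
f^*M(I)\to M(J),\qquad f:I\to J.
\end{equation}
The complex $\Hom(M,N)$ is the limit of the complexes $\Hom(f^*M(I),N(J))$ over the twisted arrow category of $\bF$. Evaluation at $I$ has a left adjoint $F_I$, given by
\[
(F_I\cG)(J)=\bigoplus_{f:I\to J}f^*\cG .
\]

The category $\cC$ has two presentably symmetric monoidal structures, both with unit $\cO$. One is the pointwise product $\otimes$. The other is the Day convolution $*$ for $\sqcup$ \cite[Section 2.2.6]{lurie}. For a set $C$ of blocks of $J$, let $J_C\subset J$ be their union. Then
\begin{equation}\label{equationday}
(M*N)(J)=\colim_{C\cap C'=\emptyset}M(J_C)\otimes N(J_{C'}).
\end{equation}
Indeed, a morphism $I\sqcup I'\to J$ factors through a smallest $J_C\sqcup J_{C'}$, so these inclusions are cofinal in the usual formula.

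We write $\CAlg(\cC)$ and $\Mod_A(\cC)$ for commutative algebras and modules with respect to $*$. A commutative algebra is a lax symmetric monoidal section. It has structure maps
\begin{equation}\label{equationmultiplication}
\cO\to A(\emptyset),\qquad A(I)\otimes A(J)\to A(I\sqcup J).
\end{equation}
The pointwise product is lax symmetric monoidal with respect to $*$. It makes $\CAlg(\cC)$ a symmetric monoidal category whose unit $\cO$ is initial.

\begin{definition}
An object of $\cC$ is \emph{cartesian} if \eqref{equationstructure} is an equivalence for all surjective morphisms, and \emph{weakly cartesian} if this holds for all diagonal maps. An algebra $A\in\CAlg(\cC)$ is
\begin{itemize}
\item \emph{multiplicative} if the maps \eqref{equationmultiplication} are equivalences,
\item an \emph{oplax factorization algebra} if it is multiplicative and weakly cartesian,
\item a \emph{factorization algebra} if it is multiplicative and cartesian.
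\end{itemize}
Each of these classes is closed under $\otimes$. We write $\Fact$ for the category of factorization algebras.
\end{definition}

\begin{remark}
This is the homotopy coherent form of the unital factorization algebras of \cite[Section 3.4]{bd}; see also \cite{raskin}. The \emph{underlying $D$-module} of $A$ is $A(\pt)$. In the oplax case, the factorization map $A(\{1,2\})\to A(\pt)\boxtimes A(\pt)$ off the diagonal need not be invertible. Such objects are a unital version of the chiral commutative coalgebras of \cite{fg}.
\end{remark}

\subsection{Modules}

For $I\in\bF$, let $\cC_I$ be the category of sections over the category $\bF_{I/}$ of morphisms $f:I\to J$. Then $(\cC,*)$ acts on $\cC_I$ by the formula \eqref{equationday}, where $C'$ is now required to contain all blocks which meet $f(I)$. The category $\cD(I)$ acts pointwise, and the two actions commute. Thus $\Mod_A(\cC_I)$ has homomorphism objects $\uHom_A(P,N)\in\cD(I)$.

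We write $M\mapsto M|_I$ for the restriction functor $\cC\to\cC_I$. Its left adjoint is given by $(u_!P)(J)=\bigoplus_{f:I\to J}P(f)$, and it commutes with the action of $\cC$.

\begin{definition}
The \emph{vacuum module} of $A$ over $U_I$ is $\Vac_I:=A|_I\in\Mod_A(\cC_I)$.
\end{definition}

For $A\in\Fact$, the \emph{factorization modules} are the cartesian $P\in\Mod_A(\cC_I)$ whose action maps $A(K)\otimes P(J)\to P(K\sqcup J)$ are equivalences. They form a full subcategory containing $\Vac_I$. Homomorphisms between them can therefore be computed in $\Mod_A(\cC_I)$, by the bar resolution
\begin{equation}\label{equationbar}
\Hom_A(P,N)=\mathrm{Tot}\ \Hom(A^{*\bullet}*P,N).
\end{equation}

\subsection{Swiss cheese actions and centres}

\begin{definition}\label{definitioncentre}
Let $\mathcal{K}$ be a full symmetric monoidal subcategory of $(\CAlg(\cC),\otimes)$, and let $A\in\mathcal{K}$. A \emph{Swiss cheese action} on $A$ is an associative algebra $B$ in $\mathcal{K}$ together with a left $B$-module structure on $A$. A \emph{centre} of $A$ in $\mathcal{K}$ is an object which represents the functor
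\[
\mathcal{K}\ni B\mapsto\Map_{A/}(B\otimes A,A).
\]
\end{definition}

Since the unit is initial, this is Lurie's centralizer of the identity of $A$. Its existence implies the universal property asked for by Kontsevich.

\begin{proposition}\cite[Proposition 5.3.1.8]{lurie}\label{propositionlurie}
If $Z$ is a centre of $A$ in $\mathcal{K}$, then the universal map $Z\otimes A\to A$ extends to a terminal object of the category of Swiss cheese actions on $A$.
\end{proposition}

\section{Swiss cheese construction for factorization algebras}\label{sectionconstruction}

\subsection{Multiplicative algebras}

Fix $J\in\bF$. The \emph{cube} of $M\in\cC$ at $J$ is the functor $C\mapsto M(J_C)\in\cD(J)$ on the poset of sets of blocks of $J$. Cubes have a pointwise product, and a Day convolution given by \eqref{equationday}. Taking the cube preserves colimits and both products, and the cubes at all $J$ together detect equivalences.

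Let $h_C$ be the cube with value $\cO$ on the sets containing $C$ and $0$ elsewhere. The cubes $h_C\otimes\cG$, for $\cG\in\cD(J)$, generate under colimits. We have
\begin{equation}\label{equationcubes}
h_C*h_{C'}=\begin{cases}h_{C\cup C'}&\text{if $C\cap C'=\emptyset$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{lemmacoreflective}
The multiplicative algebras are closed under colimits in $\CAlg(\cC)$, and their inclusion has a right adjoint.
\end{lemma}

\begin{proof}
An algebra $B$ is multiplicative when, in each of its cubes, all the maps $\bigotimes_{c\in C}B(c)\to B(C)$ are equivalences. This holds for $\cO$. It is preserved by sifted colimits, which are computed pointwise. The coproduct of $B$ and $B'$ is $B*B'$. The poset of pairs of disjoint subsets of $C$ is a product of spans indexed by $C$. So, if $B$ and $B'$ are multiplicative, \eqref{equationday} gives
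\[
(B*B')(C)\simeq\bigotimes_{c\in C}\big(B(c)\amalg_{\cO}B'(c)\big)=\bigotimes_{c\in C}(B*B')(c).
\]
This proves closure under colimits. The subcategory is accessible, because it is defined by inverting a set of transformations between accessible functors. It is therefore presentable, and the adjoint functor theorem applies.
\end{proof}

For $A\in\CAlg(\cC)$, the functor $-\otimes A$ is lax symmetric monoidal for $*$ and sends $\cO$ to $A$. So it lifts to a lax symmetric monoidal functor
\[
T_A:(\cC,*)\to(\Mod_A(\cC),*_A).
\]
This functor preserves colimits. Let $R_A$ be its right adjoint.

\begin{lemma}\label{lemmacoherence}
If $A$ is multiplicative, then $T_A$ is symmetric monoidal. Hence, for $B\in\CAlg(\cC)$ and $Y\in\CAlg(\cC)_{A/}$, there is a natural equivalence
\[
\Map_{A/}(B\otimes A,Y)\simeq\Map(B,R_AY).
\]
\end{lemma}

\begin{proof}
The unit is preserved by construction. For the binary product, we may work with cubes and consider only the generators $h_C$. Since $A$ is multiplicative, the map
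\[
A*(h_C\otimes A(C))\to h_C\otimes A
\]
is an equivalence: its value at $C''\supset C$ is $A(C''\setminus C)\otimes A(C)\to A(C'')$. Thus $T_Ah_C$ is the free module on $h_C\otimes A(C)$. The comparison map $T_Ah_C*_AT_Ah_{C'}\to T_A(h_C*h_{C'})$ is then the map of free modules induced by the multiplication
\[
(h_C*h_{C'})\otimes A(C)\otimes A(C')\to(h_C*h_{C'})\otimes A(C\cup C').
\]
If $C$ and $C'$ are disjoint, this is an equivalence. Otherwise both sides vanish by \eqref{equationcubes}. The last statement is the induced adjunction on commutative algebras.
\end{proof}

\subsection{The Hochschild object}

\begin{definition}
For $A\in\Fact$, the \emph{Hochschild object} $\Hoch(A)$ is the image of the algebra $R_AA$ under the right adjoint of Lemma \ref{lemmacoreflective}.
\end{definition}

To compute it, we first describe $R_A$. For $\cG\in\cD(I)$ we have $F_I\cG\otimes A\simeq u_!(\cG\otimes\Vac_I)$ as $A$-modules. By adjunction,
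\begin{equation}\label{equationra}
(R_AN)(I)\simeq\uHom_A(\Vac_I,N|_I).
\end{equation}

\begin{lemma}\label{lemmabasechange}
If $N\in\Mod_A(\cC)$ is weakly cartesian, then so is $R_AN$.
\end{lemma}

\begin{proof}
Let $d:I\to I'$ be a diagonal map, and $i:U_{I'}\to U_I$ the closed embedding. Then $\bF_{I'/}$ is a full subcategory of $\bF_{I/}$, and the restriction $\rho:\cC_I\to\cC_{I'}$ commutes with the action of $\cC$. By \eqref{equationra}, we must show that
\[
\Hom_A(i_!\cG\otimes\Vac_I,N|_I)\to\Hom_A(\cG\otimes\Vac_{I'},N|_{I'})
\]
is an equivalence for all $\cG\in\cD(I')$. Let $\rho_*$ be the right adjoint of $\rho$, and let $K$ be the fibre of $N|_I\to\rho_*\rho(N|_I)$. By \eqref{equationbar}, it is enough to prove that $\Hom(P,K)=0$ whenever each $P(f)$ is supported on the preimage of $U_{I'}$.

Let $f:I\to J$. If $f$ sends two elements identified by $d$ to different blocks, the preimage of $U_{I'}$ in $U_J$ is empty. Otherwise, let $J\to J'$ be the diagonal map which makes these identifications. The preimage is then given by $i_J:U_{J'}\to U_J$, and $J\to J'$ is initial among maps from $f$ to objects of $\bF_{I'/}$. Therefore
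\[
(\rho_*\rho(N|_I))(f)=i_{J*}N(J')\simeq i_{J*}i_J^*N(J).
\]
The functor $i_{J*}$ is fully faithful because $i_{J!}$ is. Hence $i_J^*K(f)=0$. In both cases, $K(f)$ receives no non-zero map from an object supported on the preimage. So all the terms $\Hom(g^*P(f),K(gf))$ of the limit which computes $\Hom(P,K)$ vanish.
\end{proof}

\subsection{The part supported on the diagonal}

For a non-empty finite set $I$, let $\Pi(I)$ be the poset of partitions of $I$ with at least two blocks. The open sets $j_\pi:U_{(I,\pi)}\to X^I$, for $\pi\in\Pi(I)$, are closed under intersection and cover the complement of $\Delta$.

\begin{definition}
For $M\in\cC$, we put
\[
M^\circ(I):=\lim_{\pi\in\Pi(I)}j_{\pi*}M(I,\pi),\qquad \Gamma M(I):=\mathrm{fib}\big(M(I)\to M^\circ(I)\big).
\]
\end{definition}

Note that $\Gamma M(\pt)=M(\pt)$. If $M$ is cartesian, then $\Gamma M(I)\simeq\Delta_!M(\pt)$ by (D1) and (D2).

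The functor $M\mapsto\Gamma M(I)$ has a left adjoint $\Phi_I$, which sends $\cG$ to the cofibre of $\colim_\pi F_{(I,\pi)}\cG\to F_I\cG$. A function $f:I\to J$ is a morphism $(I,\pi)\to J$ exactly when the partition pulled back from $J$ refines $\pi$. The poset of such $\pi\in\Pi(I)$ is contractible if $f(I)$ meets several blocks, and empty otherwise. Therefore
\begin{equation}\label{equationphi}
(\Phi_I\cG)(J)=\bigoplus_{f(I)\text{ in one block}}f^*\cG .
\end{equation}

\begin{lemma}\label{lemmagamma}
Let $d:I\to I'$ be a surjection of non-empty finite sets. If $d^*M(I,d^{-1}\pi')\to M(I',\pi')$ is an equivalence for all $\pi'\in\Pi(I')$, then so is $d^*M^\circ(I)\to M^\circ(I')$. In particular, $d^*\Gamma M(I)\simeq\Gamma M(I')$ when $M$ is weakly cartesian.
\end{lemma}

\begin{proof}
The functor $d^*$ commutes with the finite limit and with $j_{\pi*}$. The set $U_{(I,\pi)}$ misses $X^{I'}$ unless $\pi$ is of the form $d^{-1}\pi'$. The remaining partitions thus contribute zero terms. They are closed under refinement, so they can be dropped from the limit.
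\end{proof}

\begin{lemma}\label{lemmasamegamma}
The map $\Gamma\Hoch(A)(I)\to\Gamma R_AA(I)$ is an equivalence.
\end{lemma}

\begin{proof}
By \eqref{equationphi}, each cube of $\Phi_I\cG$ has the form $\bigoplus_c h_c\otimes M_c$, where $c$ runs over the blocks. As $h_c*h_c=0$, the free commutative algebra on this cube is the coproduct of the multiplicative algebras $\cO\oplus(h_c\otimes M_c)$. By the proof of Lemma \ref{lemmacoreflective}, the free commutative algebra on $\Phi_I\cG$ is therefore multiplicative. It has the same maps to $\Hoch(A)$ as to $R_AA$, and we conclude by adjunction.
\end{proof}

\subsection{The universal property}

\begin{theorem}\label{theoremoplax}
Let $A$ be a factorization algebra. Then $\Hoch(A)$ is an oplax factorization algebra, and it is the centre of $A$ among oplax factorization algebras. Its underlying $D$-module is $\uHom_A(\Vac_\pt,\Vac_\pt)$.
\end{theorem}

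\begin{proof}
Put $Z=\Hoch(A)$. By Lemma \ref{lemmacoherence}, $Z$ is the centre of $A$ among multiplicative algebras. The formula for $Z(\pt)$ follows from Lemma \ref{lemmasamegamma} and \eqref{equationra}.

It remains to show that $d^*Z(I)\to Z(I')$ is an equivalence for every diagonal map $d:I\to I'$. We use induction on the cardinality of $I$. If $I$ has several blocks, the claim follows from the induction hypothesis and multiplicativity. If $I$ has one block, the previous case and Lemma \ref{lemmagamma} give $d^*Z^\circ(I)\simeq Z^\circ(I')$. Moreover, $R_AA$ is weakly cartesian by Lemma \ref{lemmabasechange}, so $d^*\Gamma Z(I)\simeq\Gamma Z(I')$ by Lemmas \ref{lemmagamma} and \ref{lemmasamegamma}. The fibre sequence $\Gamma Z\to Z\to Z^\circ$ gives the claim.
\end{proof}

\section{The chiral Swiss cheese conjecture}\label{sectionconjecture}

\subsection{The locality condition}

For a non-empty finite set $I$ and $N\in\cC_I$, put $\Gamma_\Delta N:=\Delta_!\cO\otimes N$. It is the local cohomology of $N$ along the main diagonal of $X^I$.

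\begin{definition}\label{definitionlocal}
A factorization algebra $A$ is \emph{local} if, for every non-empty finite set $I$, the object
\[
\uHom_A(\Vac_I,\Gamma_\Delta\Vac_I)\in\cD(X^I)
\]
is supported on the main diagonal.
\end{definition}

Each section of $\Gamma_\Delta\Vac_I$ is killed by a power of the ideal of the diagonal. Informally, locality asks that one power suffice for all the values of a given cocycle.

\begin{lemma}\label{lemmalocal}
For $A\in\Fact$, there is an equivalence $\Gamma R_AA(I)\simeq\uHom_A(\Vac_I,\Gamma_\Delta\Vac_I)$.
\end{lemma}

\begin{proof}
Let $\mathcal{S}\subset\bF_{I/}$ consist of the $f$ whose image meets several blocks. It is closed under postcomposition. Let $e\in\cC_I$ be the quotient of $\cO|_I$ which is $0$ on $\mathcal{S}$ and $\cO$ elsewhere. The functor $e\otimes-$ commutes with the action of $\cC$, and \eqref{equationphi} gives
\begin{equation}\label{equatione}
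\Phi_I\cG\otimes A\simeq u_!(e\otimes P),\qquad P:=\cG\otimes\Vac_I.
\end{equation}
So $\Hom(\cG,\Gamma R_AA(I))\simeq\Hom_A(e\otimes P,\Vac_I)$. We claim that both maps in
\[
\Hom_A(e\otimes P,\Vac_I)\leftarrow\Hom_A(e\otimes P,\Gamma_\Delta\Vac_I)\to\Hom_A(P,\Gamma_\Delta\Vac_I)
\]
are equivalences. Let $j$ be the complement of $\Delta$. By \eqref{equationbar}, it suffices to prove two statements about $Q\in\cC_I$.

First, if $Q$ vanishes on $\mathcal{S}$, then $\Hom(Q,j_*j^*\Vac_I)=0$. This holds because $j_*j^*\Vac_I$ is the right Kan extension of its restriction to $\mathcal{S}$. Indeed, among the maps from $f:I\to J$ to objects of $\mathcal{S}$, the refinements form an initial subcategory. The corresponding open sets are closed under intersection and cover the complement of the preimage of $\Delta$ in $U_J$, so (D1) applies.

Second, if $Q$ vanishes outside $\mathcal{S}$, then $\Hom(Q,\Gamma_\Delta\Vac_I)=0$. This holds term by term, since $\Gamma_\Delta\Vac_I$ vanishes on $\mathcal{S}$.
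\end{proof}

\subsection{A formula for free commutative algebras}

For $L\in\cD(X)$, let $\Lambda L\in\cC$ be the realisation of the simplicial object $[n]\mapsto F_{[n]}(\Delta_!L)$, where $[n]=\{0,\ldots,n\}$ has one block. In other words, $\Lambda$ is left adjoint to $M\mapsto\mathrm{Tot}\,\Delta^*M([\bullet])$. If $M$ is weakly cartesian, this cosimplicial object is constant, so
\begin{equation}\label{equationlambda}
\Hom(\Lambda L,M)\simeq\Hom(L,M(\pt)).
\end{equation}

Consider the stratum of $U_J$ on which the coordinates take distinct values $x_1,\ldots,x_r$ on given subsets $J_1,\ldots,J_r$. There, the summand of $F_{[n]}(\Delta_!L)(J)$ indexed by $f:[n]\to J$ is $x_s^*L$ if $f$ lands in $J_s$, and zero if $f$ lands in none of the $J_s$. The simplicial set $[n]\mapsto J_s^{[n]}$ is contractible, so $\Lambda L$ restricts to $\bigoplus_s x_s^*L$. By (D2), $\Lambda L$ is cartesian and sends $\sqcup$ to $\oplus$.

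It follows that the pointwise symmetric algebra
\[
S(L):=\Sym^{\otimes}(\Lambda L)
\]
is a factorization algebra. It is the one attached to the commutative $D$-algebra $\Sym\,L$. It is graded and augmented. Any $N\in\cC$ is an $S(L)$-module through the augmentation.

\begin{definition}
For $N\in\cC$, a non-empty finite set $I$ and $p\geq0$, let $H_p(L,N;I)\in\cD(X^I)$ represent the functor
\[
\cG\mapsto\Hom\big(\cG\boxtimes L^{\boxtimes p},\Gamma N(I+\{1,\ldots,p\})\big)^{\Sigma_p}.
\]
\end{definition}

The next lemma is a counterpart of the computation in \cite[Section 2]{tamarkin}.

\begin{lemma}\label{lemmakoszul}
Let $S=S(L)$, and let $\Psi_p\cG$ be the part of degree $p$ of $\cO*_S(\Phi_I\cG\otimes S)$. For $N$ weakly cartesian, there are natural equivalences
\[
\Hom(\Psi_p\cG,N)\simeq\Hom(\cG,H_p(L,N;I)),\qquad\Gamma R_SN(I)\simeq\prod_{p\geq0}H_p(L,N;I).
\]
\end{lemma}

\begin{proof}
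For $f:I\to J$, write $J=J'\sqcup J''$, where $J'$ is the union of the blocks which meet $f(I)$. Let $B$ be an augmented multiplicative algebra. The cube $C\mapsto B(J'\sqcup J_C)$, indexed by the sets of blocks of $J''$, is the free $B$-module on $B(J')$. Therefore
\begin{equation}\label{equationinner}
(\cO*_BB|_I)(f)\simeq B(J').
\end{equation}

Pairs $(B,P)$, made of an augmented algebra and a module in $\cC_I$, form a symmetric monoidal category under $\otimes$. The functor $(B,P)\mapsto\cO*_BP$ is left adjoint to the symmetric monoidal functor $P\mapsto(\cO,P)$, so it is oplax symmetric monoidal. By \eqref{equationinner}, it is symmetric monoidal on the pairs $(B,B|_I)$ with $B$ multiplicative. Hence $\cO*_SS|_I$ is a graded commutative algebra for $\otimes$. Its part of degree one is the cofibre $\Lambda'$ of $\Lambda L*\cO|_I\to\Lambda L|_I$, whose value at $f$ is $\Lambda L(J')$. By \eqref{equationinner} again, the map $\Sym^\otimes(\Lambda')\to\cO*_SS|_I$ is an equivalence. Using \eqref{equatione}, we obtain
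\[
\Psi_p\cG\simeq u_!\big(e\otimes\cG\otimes\Lambda'^{\otimes p}\big)_{\Sigma_p}.
\]

Now insert the simplicial definition of $\Lambda L$ in each factor. Passing from $\Lambda L|_I$ to $\Lambda'$ discards the summands indexed by maps $[n]\to J''$. Tensoring with $e$ discards the $f$ for which $J'$ has several blocks. What remains are the summands for which $I$ and all the $[n_s]$ land in one block. So, before taking coinvariants, we have the realisation of the multisimplicial object
\[
([n_1],\ldots,[n_p])\mapsto\Phi_{I+[n_1]+\cdots+[n_p]}(\cG\boxtimes\Delta_!L\boxtimes\cdots\boxtimes\Delta_!L).
\]
Applying $\Hom(-,N)$ gives $\Hom(\cG\boxtimes L^{\boxtimes p},d^*\Gamma N(I+[n_1]+\cdots+[n_p]))$, where $d$ collapses each $[n_s]$ to a point. By Lemma \ref{lemmagamma}, this multicosimplicial object is constant. This proves the first formula. The second follows by adjunction.
\end{proof}

\subsection{Proof of the locality criterion}

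Call a map $g:Y'\to Y$ between weakly cartesian commutative algebras \emph{invisible} if $\Map(B,g)$ is an equivalence for every $B\in\Fact$.

\begin{lemma}\label{lemmainvisible}
If $g$ is invisible, then $\Gamma Y'(I)\to\Gamma Y(I)$ is an equivalence for all $I$.
\end{lemma}

\begin{proof}
We start with $I=\pt$. Let $S=S(L)$, and point $\Map(S,Y)$ by the composite $S\to\cO\to Y$. In characteristic zero, the cochain algebra of the circle is the trivial square-zero extension $k\oplus k[-1]$. So $Y^{S^1}$ is the trivial square-zero extension $Y\oplus Y[-1]$. If $\mathbb{L}_S$ denotes the cotangent complex of $S$ in $\CAlg(\cC)$, we get
\[
\Omega\Map(S,Y)\simeq\Map(\cO*_S\mathbb{L}_S,Y[-1]),
\]
naturally in $Y$. Since $S$ is graded with $\cO$ in degree zero, $\cO*_S\mathbb{L}_S$ is graded with $\Lambda L$ in degree one. By \eqref{equationlambda}, $\Map(L,Y(\pt)[-1])$ is a natural retract of $\Omega\Map(S,Y)$. As $L$ is arbitrary, $g$ is an equivalence at $\pt$.

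Next, regard $Y'$ and $Y$ as $S$-algebras through the augmentation. The algebras $R_SY'$ and $R_SY$ are weakly cartesian by Lemma \ref{lemmabasechange}. By Lemma \ref{lemmacoherence}, $\Map(B,R_SY)$ is the fibre of $\Map(B\otimes S,Y)\to\Map(S,Y)$, so $R_Sg$ is invisible too. Let $K$ be the fibre of $g$. The first step gives $(R_SK)(\pt)=0$. By Lemma \ref{lemmakoszul}, $H_p(L,K;\pt)=0$ for all $p$ and $L$. Taking $L=L_1\oplus\cdots\oplus L_p$ and passing to a summand, we find
\[
\Hom\big(\cG\boxtimes L_1\boxtimes\cdots\boxtimes L_p,\Gamma K(\pt+\{1,\ldots,p\})\big)=0 .
\]
We conclude by (D3).
\end{proof}

\begin{theorem}\label{theoremmain}
For a factorization algebra $A$, the following are equivalent:
\begin{enumerate}
\item $A$ is local,
\item $\Hoch(A)$ is a factorization algebra,
\item $A$ has a centre in $\Fact$.
\end{enumerate}
In this case $\Hoch(A)$ is the centre. It is an associative algebra in $\Fact$ with underlying $D$-module $\uHom_A(\Vac_\pt,\Vac_\pt)$, and it gives the terminal Swiss cheese action on $A$.
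\end{theorem}

\begin{proof}
Assume (1) and put $Z=\Hoch(A)$. By Theorem \ref{theoremoplax}, we only have to show that \eqref{equationstructure} is an equivalence for refinements. We use induction on the cardinality of $I$. As before, multiplicativity reduces us to the case where $I$ has one block, and shows that the $Z(I,\pi)$, for $\pi\in\Pi(I)$, glue to an object $Z_U$ on the complement $j:U\to X^I$ of $\Delta$. So there is a fibre sequence
\[
\Gamma Z(I)\to Z(I)\to j_*Z_U .
\]
Its first term is supported on $\Delta$, by Lemmas \ref{lemmasamegamma} and \ref{lemmalocal}. Hence $j^*Z(I)\simeq Z_U$, which proves (2).

If (2) holds, then (3) and the last assertions follow from Theorem \ref{theoremoplax} and Proposition \ref{propositionlurie}.

Finally, let $Z'$ be a centre of $A$ in $\Fact$. By Lemma \ref{lemmacoherence}, its action on $A$ corresponds to an invisible map $Z'\to R_AA$. By Lemma \ref{lemmainvisible}, $\Gamma R_AA(I)\simeq\Gamma Z'(I)\simeq\Delta_!Z'(\pt)$. So $A$ is local by Lemma \ref{lemmalocal}.
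\end{proof}

\section{Action on the Hochschild cochains of a vertex algebra}\label{sectionvertex}

\subsection{Algebras with finitely many free generators}

\begin{definition}
A factorization algebra $A$ is \emph{of finite PBW type} if $A(\pt)$ is concentrated in cohomological degree $0$, and $A$ is the colimit of an $\mathbb{N}$-filtered commutative algebra $A_\bullet$ in $\cC$ with $\mathrm{gr}\,A_\bullet\simeq S(L)$. Here $L$ is a coherent $D$-module, graded in positive degrees.
\end{definition}

This covers the Kac-Moody and Virasoro algebras on a curve, at every level \cite[Section 3.7]{bd}. It also covers the vertex algebras which are freely generated by finitely many fields of positive weight, each generator being placed in the filtration degree given by its weight.

\begin{proposition}\label{propositionpbw}
A factorization algebra of finite PBW type is local.
\end{proposition}

\begin{proof}
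Let $cA$ be the constant filtered object with value $A$. Since $c$ is right adjoint to the colimit,
\[
\Hom(\cG,\Gamma R_AA(I))\simeq\Hom_{A_\bullet}(\Phi_I\cG\otimes A_\bullet,cA).
\]
The module $cA$ is the limit of its truncations to filtration degrees at most $q$. The $q$-th layer of this tower is $A$ placed in degree $q$, on which $A_\bullet$ acts through $A_0=\cO$. Homomorphisms into this layer only depend on the associated graded of the source. They are the maps to $A$ from the part of filtration degree $q$ of $\cO*_S(\Phi_I\cG\otimes S)$.

Let $m$ be the top degree of $L$. By Lemma \ref{lemmakoszul}, $\Gamma R_AA(I)$ is the limit of a tower whose $q$-th layer is a summand of
\[
\bigoplus_{q/m\leq p\leq q}H_p(L,A;I).
\]
Now $H_p(L,A;I)$ consists of the $\Sigma_p$-invariant derived homomorphisms from $L^{\boxtimes p}$ to $\Delta_!A(\pt)$, linear for the differential operators in the last $p$ variables. Since $L$ is coherent, its formation commutes with restriction to open subsets of $X^I$. So it is supported on $\Delta$. Moreover, $\Delta_!$ raises cohomological degrees by the codimension, so $H_p(L,A;I)$ lies in degrees at least $p$. Hence each cohomology sheaf of $\Gamma R_AA(I)$ agrees with that of a finite stage of the tower, and it is supported on $\Delta$.
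\end{proof}

\begin{example}
Let $X$ be a curve and $L=\cO$, so that $A=S(L)$ is the polynomial algebra $k[b]$ with the zero derivation. Then $H_p(L,A;\pt)=A(\pt)[-2p]$. So the cohomology of $\Hoch(A)(\pt)$ has a copy of $k[b]\otimes\cO$ in each even degree $2p\geq 0$. This agrees with the Hochschild-Pirashvili cohomology of order $2$ of $k[b]$, considered in \cite{deleger}. It also shows that one must use derived factorization modules, rather than the abelian category of modules over the vertex algebra.
\end{example}

\subsection{A vertex algebra without centre}

From now on, $X=\mathbb{A}^1$ and $G=\mathbb{G}_a\rtimes\mathbb{G}_m$. For $J\neq\emptyset$, $\cD(J)$ is the derived category of graded modules over the translation-invariant differential operators on $U_J$. We call this grading the \emph{weight}. The coordinates $z_j$ have weight $-1$ and the derivations $\partial_j$ have weight $1$. In particular, $\cD(\pt)$ consists of graded complexes of $k[T]$-modules.

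A $\mathbb{Z}$-graded vertex algebra $V$ defines an object $A\in\Fact$ \cite{bd,fbz}. Each $A(J)$ is a $D$-module in cohomological degree $0$, with no section supported on the diagonals. The sections of $A(\pt)$ form the space $V[z]$, on which $\partial$ acts by $T+d/dz$. The polar part of a product $u(y)v(z)$ is $\sum_{n\geq0}(u_{(n)}v)(z)(y-z)^{-n-1}$. We apply the terms \emph{local} and \emph{centre} to $V$ through $A$.

\begin{proposition}\label{propositioncounterexample}
The free commutative vertex algebra on generators $b_1,b_2,\ldots$, with $b_i$ of weight $i$, has no centre in $\Fact$.
\end{proposition}

\begin{proof}
Here $A=S=S(L)$, with $L=\bigoplus_iD_Xb_i$. The diagonal of $L$ induces a counital map of algebras $\nu:S\to S\otimes S$. An $S$-linear map $\phi:M\otimes S\to\cO$ gives the $S$-linear map $(\phi\otimes1)(1\otimes\nu):M\otimes S\to S$, and composing with the augmentation returns $\phi$. Thus $R_S\cO$ is a retract of $R_SS$. By Lemma \ref{lemmakoszul}, $H_1(L,\cO;\{1,2\})$ is a retract of $\Gamma R_SS(\{1,2\})$.

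Up to a shift, this retract is the graded product over $i$ of copies of the local cohomology of $k[z_2-z_1,z_3-z_1]$ at the origin, the weights of the $i$-th copy being lowered by $i$. The family
\[
\big((z_2-z_1)^{-i}(z_3-z_1)^{-1}\big)_{i\geq1}
\]
is homogeneous of weight $1$, and no power of $z_2-z_1$ kills it. So $S$ is not local, and we apply Theorem \ref{theoremmain}.
\end{proof}

\subsection{Reduction to modules at one point}

Write $\hom(P,N)$ for the graded complex underlying $\uHom(P,N)\in\cD(I)$. Its elements are the homomorphisms which are not required to commute with the $\partial_i$, for $i\in I$. Let $\delta$ be the graded complex underlying $\Delta_!\cO\in\cD(X^I)$. It is the local cohomology at the origin of the ring $k[z_i-z_j]$. So it lies in a single cohomological degree and in non-negative weights.

\begin{lemma}\label{lemmaonepoint}
For $A\in\Fact$, there is an equivalence of graded complexes
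\[
\hom_A(\Vac_\pt,\Vac_\pt\otimes_k\delta)\simeq\hom_A(\Vac_I,\Gamma_\Delta\Vac_I).
\]
\end{lemma}

\begin{proof}
Choose $x\in I$. It gives a restriction functor $P\mapsto P|_I$ from $\cC_\pt$ to $\cC_I$, with natural maps $Q*(P|_I)\to(Q*P)|_I$ for $Q\in\cC$. The identity of $\delta$ is an element of $\hom(\cO\otimes_k\delta,\Delta_!\cO)$. Restricting and composing with it gives natural maps
\[
\kappa:\hom(Q*P,\Vac_\pt\otimes_k\delta)\to\hom(Q*(P|_I),\Gamma_\Delta\Vac_I).
\]
By \eqref{equationbar}, it suffices to show that $\kappa$ is an equivalence for all $Q\in\cC$ and $P\in\cC_\pt$. Both sides send colimits in $Q$ or $P$ to limits. So we may assume that $Q$ is freely generated by an object of $\cD(K)$, and $P$ by an object of $\cD(J)$, with $x\in J$. Let $\cG\in\cD(K\sqcup J)$ be the product of these two objects. The source of $\kappa$ then consists of the derived homomorphisms
\[
\cG\to A(K\sqcup J)\otimes_k\delta
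\]
which are linear for the functions and for the $\partial_j$ with $j\neq x$.

Let $Y$ be the disjoint union of the sets $K$, $J$ and $I\setminus\{x\}$. Let $U'\subset U_{K\sqcup J}\times X^{I\setminus\{x\}}$ be the open set where the coordinates in $I$ avoid those in $K$. Comparing summands as for \eqref{equationphi}, we see that $Q*(P|_I)$ is the colimit of the sections freely generated by $\cG$ at $(Y,\pi)$, over the partitions $\pi$ with $U_{(Y,\pi)}\subset U'$. These open sets cover $U'$ and are closed under intersection. By (D1), the target of $\kappa$ consists of the derived homomorphisms $\cG\to\Gamma_\Delta A(Y)$ over $U'$ which are linear for the functions and for the $\partial_j$ with $j\notin I$.

The preimage of $\Delta$ in $U'$ is $U_{K\sqcup J}$. Since $A$ is cartesian, (D2) identifies $\Gamma_\Delta A(Y)$ over $U'$ with $A(K\sqcup J)\otimes_k\delta$. Then $\kappa$ is the adjunction equivalence for the extension of scalars from $U_{K\sqcup J}$ to $U'$.
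\end{proof}

Now let $A$ come from a vertex algebra. We describe the left-hand side of Lemma \ref{lemmaonepoint} by an abelian category. For $J\in\bF$ with a base point $x$, let $\cO_J$ and $D_J$ be the rings of functions and of differential operators on $U_J\cap\{z_x=0\}$.

\begin{definition}
Let $\cA$ be the abelian category whose objects $N$ consist of
\begin{itemize}
\item a graded $D_J$-module $N(J)$ for each pointed $J$,
\item functorial $D_{J'}$-linear maps $\cO_{J'}\otimes_{\cO_J}N(J)\to N(J')$ for pointed morphisms $J\to J'$,
\item action maps $A(K)\otimes_kN(J)\to N(K\sqcup J)$ which are natural, associative, unital and linear for the differential operators.
\end{itemize}
Here $A(K)$ stands for its space of sections over $U_K$. We write $\Vac\in\cA$ for the restriction of $\Vac_\pt$ to $z_x=0$.
\end{definition}

The weight zero part of $N(J)$ is corepresented by the free module $P_J$ with
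\begin{equation}\label{equationprojective}
P_J(J')=\bigoplus_{f:J\to J'}A(J'_f)\otimes f^*D_J,
\end{equation}
where $f$ is pointed and $J'_f$ is the union of the blocks which miss $f(J)$.

\begin{lemma}\label{lemmaext}
For a graded vector space $W$, the weight zero part of $\hom_A(\Vac_\pt,\Vac_\pt\otimes_kW)$ is $R\Hom_\cA(\Vac,\Vac\otimes_kW)$.
\end{lemma}

\begin{proof}
The forgetful functor from $\cD(\pt)$ to graded complexes has the $\cD(\pt)$-linear left adjoint $k[T]\otimes-$. So $\hom_A$ is computed in the base change of $\Mod_A(\cC_\pt)$ along this functor. This base change is the category of $A$-modules with values in graded complexes of $D_J$-modules. It is generated by the weight shifts of the free modules, which are compact. The free modules are given by \eqref{equationprojective} also in the derived sense, since $f^*D_J$ is a free $\cO_{J'}$-module. So the complexes of maps between them are concentrated in degree $0$. By Morita theory, the base change is the derived category of $\cA$.
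\end{proof}

\subsection{Conformal vertex algebras}

Assume that $V$ is \emph{conformal}. All we need is an element $\omega$ of weight $2$ such that $\omega_{(0)}=T$ and $\omega_{(1)}$ is the weight operator. The usual principle that inner derivations act trivially on cohomology suggests the following statement. Some care is needed, because the modes of $\omega$ do not act on a general object of $\cA$.

\begin{lemma}\label{lemmaweight}
If $W$ is a graded vector space with $W_0=0$, then $R\Hom_\cA(\Vac,\Vac\otimes_kW)=0$.
\end{lemma}

\begin{proof}
We will construct a left exact functor $\Xi:\cA\to\cA$ on which $\omega_{(1)}$ can be defined, and then derive it.

\emph{Polar parts.} Let $y$ denote a new element and also its coordinate. For a block $c$ of $J$, let $J+_cy$ be obtained by adding $y$ to $c$. For $N\in\cA$, let $N_c(J)$ be the pushout of
\[
N(J+_cy)\leftarrow N(J)\otimes_{\cO_J}\cO_{J+_cy}\to N(J)\otimes_{\cO_J}\cO_{J\sqcup y}.
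\]
Put $q=\prod_{j\in c}(y-z_j)$, so that $\cO_{J\sqcup y}=\cO_{J+_cy}[q^{-1}]$. The quotient $\cO_{J\sqcup y}/\cO_{J+_cy}=\cO_J[y,q^{-1}]/\cO_J[y]$ is free over $\cO_J$. So $N\mapsto N_c(J)$ is exact. There are natural maps
\[
\epsilon_c:N_c(J)\to N(J\sqcup y),\qquad\Res_c:N_c(J)\to N(J).
\]
The first comes from the structure maps of $N$. The second vanishes on $N(J+_cy)$, and sends $n\otimes g$ to $n$ times the sum of the residues of $g\,dy$ at the zeros of $q$.

If $N$ is cartesian, for example $N=\Vac$ or $N=\Vac\otimes_kW$, then $\epsilon_c$ is an isomorphism. Indeed, the cone of $N(J)\otimes\cO_{J+_cy}\to N(J+_cy)$ has zero derived restriction to each divisor $y=z_j$ with $j\in c$. So it does not change when $q$ is inverted, and $N(J+_cy)[q^{-1}]=N(J\sqcup y)$. The same definitions and the same argument apply to $A$ itself, on sets without base point.

Let $a=y\,\omega\in V[y]=A(\{y\})$. For $\alpha\in A(K)$ and a block $c$ of $K$, put $\alpha_c=\epsilon_c^{-1}(a\alpha)\in A_c(K)$.

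\emph{The functor $\Xi$.} We set
\[
\Xi N(J)=\Big\{(n,(m_c))\in N(J)\oplus\bigoplus_cN_c(J)\ \Big|\ \epsilon_c(m_c)=an\text{ for all }c\Big\}.
\]
We shift the weights of the $N_c(J)$ by one, so that this is a graded $D_J$-module.

Let $f:J\to J'$ be a pointed morphism and $c'$ a block of $J'$. Choose a block $c$ containing $f^{-1}(c')$. Then $f$ extends to $J+_cy\to J'+_{c'}y$ and induces a map $N_c(J)\to N_{c'}(J')$. We define $m_{c'}$ as the image of $m_c$. There is a choice to make only when $f^{-1}(c')$ is empty. In this case the map factors as
\[
N_c(J)\xrightarrow{\epsilon_c}N(J\sqcup y)\to N(J'+_{c'}y)\to N_{c'}(J').
\]
So $m_{c'}$ is the image of $an$, it does not depend on $c$, and its residue is zero. Thus $\Xi N(J)$ is functorial in $J$. An element $\alpha\in A(K)$ acts by
\begin{equation}\label{equationaction}
\alpha\cdot(n,(m_c))=\big(\alpha n,\ (\alpha_cn)_{c\subset K},\ (\alpha m_c)_{c\subset J}\big).
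\end{equation}
By uniqueness, the $\alpha_c$ are compatible with the structure maps of $A$, and $(\alpha\beta)_c=\alpha_c\beta$ for $c\subset K$. So this action is natural, associative and unital. We have defined a left exact functor $\Xi:\cA\to\cA$.

\emph{Two natural transformations.} Let $\mathrm{Eu}$ be the sum of the weight operator and $\sum_jz_j\partial_j$. It commutes with the differential operators and with the structure maps, and it satisfies the Leibniz rule. We define $\pi,\theta:\Xi N\to N$ by
\[
\pi(n,(m_c))=n,\qquad\theta(n,(m_c))=\mathrm{Eu}(n)-\sum_c\Res_c(m_c).
\]
Both are $D_J$-linear. They commute with the structure maps, because a sum of residues is compatible with identifying poles and with splitting them into groups. We claim that, for $\alpha\in A(K)$,
\begin{equation}\label{equationward}
\mathrm{Eu}(\alpha)=\sum_c\Res_c(\alpha_c).
\end{equation}
Both sides are linear over functions. For $K=\pt$ and $\alpha=v\in V$, both are equal to $\omega_{(1)}v+z\,\omega_{(0)}v$. By the Leibniz rule, \eqref{equationward} then holds when all blocks of $K$ are singletons. The general case follows, since the refinement map from $A(K)$ to this case is injective. By \eqref{equationaction} and \eqref{equationward}, $\theta$ commutes with the action of $A$. So $\pi$ and $\theta$ are natural transformations $\Xi\Rightarrow\mathrm{id}$.

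\emph{The derived functor.} The module $\Xi N(J)$ is the kernel of
\begin{equation}\label{equationtwoterm}
N(J)\oplus\bigoplus_cN_c(J)\to\bigoplus_cN(J\sqcup y),\qquad(n,(m_c))\mapsto(\epsilon_c(m_c)-an),
\end{equation}
and both terms are exact in $N$. By \eqref{equationprojective}, the map $P_{J\sqcup y}\to P_{J+_cy}$ is a monomorphism, since each of its values is an inclusion of summands. So, if $N$ is injective, $N(J+_cy)\to N(J\sqcup y)$ is surjective, and so is \eqref{equationtwoterm}. It follows that \eqref{equationtwoterm} computes $(R\Xi\,N)(J)$ for every $N\in\cA$. In particular, $\pi:R\Xi\,N\to N$ is an isomorphism when all the $\epsilon_c$ are.

By naturality, the endomorphisms $\theta\pi^{-1}$ commute with every morphism $\Vac\to\Vac\otimes_kW[i]$ in the derived category of $\cA$. By \eqref{equationward}, $\theta\pi^{-1}$ is zero on $\Vac$, and on $\Vac\otimes_kW$ it is the weight operator of $W$. The latter is invertible, so all these morphisms are zero.
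\end{proof}

\begin{theorem}\label{theoremconformal}
Every conformal vertex algebra $V$ is local. Hence its factorization algebra $A$ has a centre in $\Fact$, and $\Hoch(A)$ gives the terminal Swiss cheese action on $A$. Moreover, $\Hoch(A)(\pt)$ is the complex $R\Hom_\cA(\Vac,\Vac)$ placed in weight zero.
\end{theorem}

\begin{proof}
Apply Lemmas \ref{lemmaext} and \ref{lemmaweight} to the weight shifts of a graded vector space $W$. We see that $\hom_A(\Vac_\pt,\Vac_\pt\otimes_kW)$ vanishes in every weight which does not occur in $W$. For $W=k$, this is the last assertion. For $W=\delta$, Lemma \ref{lemmaonepoint} shows that $\uHom_A(\Vac_I,\Gamma_\Delta\Vac_I)$ has no cohomology in negative weights. The functions $z_i-z_j$ have weight $-1$, so they act locally nilpotently on this cohomology. Therefore $A$ is local, and Theorem \ref{theoremmain} applies.
\end{proof}

\subsection{The $E_3$-action}

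In this subsection $k=\mathbb{C}$, and we forget equivariance. The following passage to topology is well known in various forms; compare \cite[Section 5.5.4]{lurie} and \cite{bzsv}. We give the construction in our setting.

\begin{lemma}\label{lemmatopological}
Consider the factorization algebras $Z$ on $\mathbb{A}^1$ such that $Z(\pt)$ is a constant complex of $D$-modules. The fibre of $Z(\pt)$ lifts to a symmetric monoidal functor from their category to $E_2$-algebras.
\end{lemma}

\begin{proof}
Stratify $U_J$ by the coincidences between coordinates. Then $Z(J)$ is constant on each stratum. By (D2), it lies in the subcategory generated under colimits and shifts by the objects $i_!\cO$, where $i$ runs over the closures of the strata. These objects are compact and regular holonomic. On regular holonomic complexes, the solution functor commutes with pullbacks and tensor products \cite[Chapter 7]{htt}. It sends our generators to constructible sheaves, that is, to functors on the exit path category \cite[Theorem A.9.3]{lurie}. We dualise the stalks and extend by colimits. Then $Z(J)$ becomes a functor from the opposite category $\mathrm{Ent}(U_J)$ of entrance paths to complexes, compatibly with pullbacks and tensor products.

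For an open disk $\mathbb{D}\subset\mathbb{C}$, let $\mathcal{E}(\mathbb{D})$ be the Grothendieck construction of the contravariant functor $J\mapsto\mathrm{Ent}(U_J\cap\mathbb{D}^J)$. Its objects are pairs $(J,u)$. A morphism $(I,u)\to(J,v)$ is a morphism $f:I\to J$ together with an entrance path from $u$ to $vf$. Disjoint union makes $\mathcal{E}$ an algebra in categories over the coloured operad of disjoint open disks in $\mathbb{C}$. The algebra $Z$ gives a lax morphism from $\mathcal{E}$ to the constant algebra given by the category of complexes. By operadic left Kan extension,
\[
\mathbb{D}\mapsto\colim_{\mathcal{E}(\mathbb{D})}Z
\]
is an algebra over this operad, and it depends on $Z$ in an oplax symmetric monoidal way.

Forgetting the partition is right adjoint to the inclusion of the objects of $\mathcal{E}(\mathbb{D})$ with at most one block, so it is cofinal. Since $Z$ is cartesian, it inverts the counit. The colimit can therefore be computed on this subcategory. There $(\pt,u)$ is terminal for any $u\in\mathbb{D}$, because $\mathbb{D}^I$ is a conical neighbourhood of the point $(u,\ldots,u)$. So the colimit is the fibre of $Z(\pt)$ at $u$. It follows that the construction is symmetric monoidal, and that the algebra obtained is locally constant. Such an algebra is an $E_2$-algebra by \cite[Theorem 5.4.5.9]{lurie}.
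\end{proof}

\begin{corollary}\label{corollarye3}
For every conformal vertex algebra over $\mathbb{C}$, the Hochschild complex $R\Hom_\cA(\Vac,\Vac)$ is an $E_3$-algebra.
\end{corollary}

\begin{proof}
By Theorem \ref{theoremconformal}, $\Hoch(A)$ is an associative algebra in $\Fact$. The graded $k[T]$-module $\Hoch(A)(\pt)$ lies in weight zero, so it is trivial and its underlying $D$-module is constant. By Lemma \ref{lemmatopological}, its fibre is an associative algebra in $E_2$-algebras. We conclude by Dunn additivity \cite[Theorem 5.1.2.2]{lurie}.
\end{proof}

\end{document}
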